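\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{{\mathcal{R}}}
\newcommand{\EE}{{\mathcal{E}}}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newcommand{\dv}{\mathop{\mathrm{div}}}
\newcommand{\QED}{\mbox{\rule[-1.5pt]{6pt}{10pt}}}
\newtheorem{claim}{Claim}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{example}[claim]{Example}
\newtheorem{remark}[claim]{Remark}
\newtheorem{remarks}[claim]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\theclaim}{\arabic{section}.\arabic{claim}}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\begin{document}

\title{Radiation Damping of Extended Charges without the Wiener Condition}
\author{Claude}
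\date{Autonomous unpublished manuscript}
\maketitle
\begin{quote}
{\small We study the Abraham model of $N$ rigid charges coupled to the
Maxwell field. Relaxation of the motion has been known for one charge
whose form factor is either small or free of real zeros. We show that it
suffices if the zeros contain no infinite arithmetic progression, as is the
case for the uniformly charged ball. Then in every finite-energy solution in
which the charges stay at bounded distances from each other the
accelerations tend to zero, and the field splits in the energy norm into
comoving Coulomb fields and a free wave. For one charge we obtain a
necessary and sufficient condition: relaxation can fail exactly when the
form factor vanishes at all nonzero multiples of one frequency.}
\end{quote}

\section{Introduction}

The question whether an accelerated charge must radiate is almost as old as
the rigid electron of Abraham \cite{Ab}. Schott \cite{Sch} noticed that a
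uniformly charged spherical shell emits nothing if its motion is periodic and
light crosses its diameter in a whole number of periods. Bohm and Weinstein
\cite{BW} argued, in a linear approximation, that an extended charge may even
oscillate in the absence of external forces. Further examples and criteria
can be found in \cite{Go}, \cite{DW} and \cite{Pe}.

The rigorous theory of the coupled equations dates from the nineties. Komech,
Spohn and Kunze \cite{KSK} proved that a confined particle interacting with a
scalar wave field comes to rest. Komech and Spohn \cite{KS} treated the
Maxwell field and showed that the acceleration of the charge tends to zero,
and Imaikin, Komech and Mauser \cite{IKM} obtained local convergence to a
uniformly moving solution. These results require the {\em Wiener condition},
namely that the Fourier transform of the charge distribution has no real
zero. It can be traded for smallness of the charge \cite{IKS1}. Asymptotics in
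the energy norm were derived in that case, and also for initial data close to
a uniformly moving solution \cite{IKS2}. The subject is surveyed in the
monographs \cite{Sp} and \cite{KK}. Radiationless motion of a charge spinning
around a fixed centre was studied in \cite{Ku}.

Two restrictions have remained. First, the Wiener condition excludes the most
familiar model, the uniformly charged ball, although the known nonradiating
motions need a very special pattern of zeros. Second, the results concern a
single charge. For several charges there are effective equations on long but
finite time scales \cite{KuS}, but the waves emitted by different particles
might cancel, and we are not aware of a relaxation theorem even under the
Wiener condition. In this paper we remove the first restriction in an optimal
way, and the second for all solutions in which the system does not break up.
The charges need not be small and the initial fields are only required to have
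finite energy.

Our setting resembles the analysis of interband transitions by Dittrich, Exner
and Hirokawa \cite{DEH}. They resolve a radiating system into a continuous
family of Friedrichs models \cite{Fr}. In each of these the decay is decided
by the value of an analytic form factor on the energy shell, and a state can
survive only where this value is zero. A similar family appears in the
nonlinear classical problem. The family is now labelled by the direction of
emission. Each member says that a surviving motion, viewed in the retarded
time of that direction, contains only frequencies at which the form factor
vanishes, and analyticity makes these frequencies sparse. No single member
forbids an accelerated motion. The new step is to combine all of them, which
turns the problem into one about tilings of the line.

Several ideas are borrowed. The use of the radiated energy comes from
\cite{KSK}, \cite{KS}, and the spectral analysis of limit trajectories from
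\cite{KoKo}. The proof of Lemma~\ref{step} is an adaptation of an argument due
to Meyer \cite{Me}, which was applied to tilings by Leptin and M\"uller
\cite{LM} and by Kolountzakis and Lagarias \cite{KL}. The power sums of
Section~V are modelled on Wood's algebraicity criterion \cite{Wo}.

The paper is arranged as follows. Section~II introduces the model and the
hypotheses. In Section~III we compute the emitted wave and show that every
limit of a solution is a nonradiating motion. Such motions are analyzed in
Section~IV if they are bounded, and in Section~V if they are not. The last
section contains the main result, Theorem~\ref{main}, and its converse for one
charge, Theorem~\ref{converse}.

\section{Description of the model}

We put the speed of light equal to one. The particles have positions
$q_a(t)\in\R^3$, masses $m_a>0$ and charges $e_a\ne0$, $a=1,\dots,N$. The charge
of each of them is spread according to a function $\varphi$, and they move in a
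static external potential $\Phi$ and magnetic field $B_{\rm ex}$. We suppose that
\begin{description}
\item{\em (a1)} $\varphi\in L^2(\R^3)$ is real, spherically symmetric, not
identically zero, and vanishes for $|x|>R$;
\item{\em (a2)} $\Phi$ is continuously differentiable and $B_{\rm ex}$ is continuous.
\end{description}
With the point sources $\rho(t)=\sum_a e_a\delta_{q_a(t)}$ and
$j(t)=\sum_a e_a\dot q_a(t)\delta_{q_a(t)}$ the equations of motion read
\begin{gather}
\partial_tE=\curl B-\varphi*j\,,\quad \partial_tB=-\curl E\,,\quad
\dv E=\varphi*\rho\,,\quad \dv B=0\,, \label{maxwell}\\
\frac{d}{dt}\,\frac{m_a\dot q_a}{\sqrt{1-\dot q_a^2}}
=e_a\Big[\varphi*E-\nabla\Phi+\dot q_a\times(\varphi*B+B_{\rm ex})\Big](t,q_a)\,.
\label{lorentz}
\end{gather}
By a {\em solution} we mean curves $q_a\in C^2([0,\infty))$ with $|\dot q_a|<1$ and a
real field $F=(E,B)\in C([0,\infty);L^2)$ which satisfy these equations, the
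first set in the sense of distributions. For existence when the coefficients
are smooth see \cite{KS}, \cite{KuS}, \cite{Sp}. A nonsmooth $\varphi$ can be
reached by mollification, but neither existence nor uniqueness is used below.

We deal with solutions in which the particles stay together:
\begin{description}
\item{\em (a3)} $\sup_{t\ge0}|q_a(t)-q_b(t)|<\infty$ for all $a,b$. Moreover, either
the curves $q_a$ are bounded, or $\Phi$, $\nabla\Phi$ and $B_{\rm ex}$ are bounded and
uniformly continuous on $\R^3$.
\end{description}
This holds for {\em every} solution in two basic situations: for one charge
without external fields, and, by conservation of energy, for any number of
charges in a confining potential, $e_a\Phi(x)\to\infty$ as $|x|\to\infty$.

\begin{proposition}\label{apriori}
Assume (a1)--(a3). Then $F$ is bounded in $L^2$ and $|\dot q_a|\le\bar v$ for some
$\bar v<1$. The functions $\varphi*F$ and $\ddot q_a$ are bounded and uniformly
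continuous.
\end{proposition}
{\sl Proof:} Let $U(t)$ be the unitary group of the free Maxwell equations. Since
$\varphi*j$ is continuous in $L^2$, we have
$\frac{d}{dt}U(-t)F(t)=-U(-t)(\varphi*j(t),0)$. Together with (\ref{lorentz}) this
shows that the energy
$$ \sum_a\bigg(\frac{m_a}{\sqrt{1-\dot q_a^2}}+e_a\Phi(q_a)\bigg)+\frac12\|F\|^2 $$
is conserved, which gives the first two claims. For $\psi\in C_0^\infty(\R^3)$ the
function $\psi*F$ has bounded derivatives in $t$ and $x$ by (\ref{maxwell}), and it
approximates $\varphi*F$ uniformly as $\psi\to\varphi$ in $L^2$. The claim about
$\ddot q_a$ then follows from (\ref{lorentz}). \quad\QED \vspace{2mm}

We write $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$ for functions on $\R^3$ and
$\tilde h(\omega)=\int e^{i\omega t}h(t)\,dt$ for functions on $\R$. The support of
$\tilde h$ is called the {\em spectrum} of $h$. The {\em form factor}
$\hat\varphi(\omega):=\hat\varphi(\omega n)$, $|n|=1$, is the Fourier transform of the even function
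$$ \varphi_1(s):=\int_{\R^2}\varphi(s,y)\,dy\,, $$
which is integrable and supported in $[-R,R]$. Hence it is a nonzero entire
function of exponential type. By Jensen's formula the symmetric set
\begin{equation}\label{Zdef}
Z:=\{\omega\in\R:\ \omega\hat\varphi(\omega)=0\}\quad\mbox{satisfies}\quad
\#(Z\cap[-L,L])\le C(1+L)\,.
\end{equation}
The Wiener condition implies $Z=\{0\}$. We replace it by the assumption
\begin{description}
\item{\em (a4)} one of the following holds:\\
(i) $Z$ contains no infinite arithmetic progression;\\
(ii) all the $e_a$ have the same sign, and $Z$ contains no set $\omega_0\Z$ with $\omega_0>0$.
\end{description}
For $N=1$ the assumption is equivalent to (ii).

\begin{example}{\rm
For the uniformly charged ball of radius one the nonzero points of $Z$ solve
$\cot\omega=1/\omega$. If $\omega_0+k\omega_1$, $k=1,2,\dots$, with $\omega_1>0$ were
solutions, they would tend to $\pi/2$ modulo $\pi$, forcing $\omega_1\in\pi\Z$. Then
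$\cot\omega$ would be constant along the progression while $1/\omega$ is not. Thus
(i) holds, although $Z$ is infinite. On the other hand, the convolution of a
radial $C_0^\infty$ function with the uniform measure on the unit sphere has
$\pi\Z\subset Z$ and violates {\em (a4)}.}
\end{example}

\section{The radiation amplitude}

For a field $F=(E,B)$, a direction $n\in S^2$ and $\omega\in\R$ we set
$$ \beta_F(\omega,n):=n\times\hat E(\omega n)+\hat B(\omega n)\,. $$
The Maxwell equations give
\begin{equation}\label{fibre}
\partial_t\beta_F=-i\omega\beta_F-\hat\varphi(\omega)\sum_a e_a\,n\times\dot q_a\,e^{-i\omega n\cdot q_a}\,.
\end{equation}
For each fixed $n$ this is the field equation of a Friedrichs model with the form
factor $\hat\varphi$. For a divergence-free field $G=(E,B)$ let $(\RR G)(n,\cdot)$ be the
function whose Fourier transform is $i\omega\beta_G(\omega,n)$. Since
\begin{equation}\label{invert}
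\beta_G(\omega,n)-\beta_G(-\omega,-n)=2n\times\hat E(\omega n)\,,\quad
\beta_G(\omega,n)+\beta_G(-\omega,-n)=2\hat B(\omega n)\,,
\end{equation}
the map $\RR$ is a multiple of an isometry from the divergence-free $L^2$ fields
onto the real vector functions in $L^2(S^2\times\R)$ which are orthogonal to $n$. It
is the translation representation of \cite{LP}.

The comoving Coulomb field of the charge $\varphi$ with velocity $v$, $|v|<1$, is
$S_v=(E_v,v\times E_v)$, where
\begin{equation}\label{soliton}
\hat E_v(k)=-i\hat\varphi(k)\,\frac{k-(v\cdot k)v}{k^2-(v\cdot k)^2}\,,\quad\mbox{so that}\quad
i\omega\beta_{S_v}=-\hat\varphi(\omega)\,\frac{n\times v}{1-n\cdot v}\,.
\end{equation}
It depends continuously on $v$ in $L^2$, and the difference
$$ G(t):=F(t)-\sum_a e_aS_{\dot q_a(t)}(\cdot-q_a(t)) $$
is divergence-free. We introduce the retarded times and velocity factors
$$ \theta_a(n,s):=s-n\cdot q_a(s)\,,\qquad
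b_a(n,s):=\frac{n\times\dot q_a(s)}{1-n\cdot\dot q_a(s)}\,, $$
and the amplitude emitted during a time interval $J$,
$$ D_J(n,\theta):=\sum_a e_a\int_J\varphi_1(\theta-\theta_a(n,s))\,\partial_sb_a(n,s)\,ds\,. $$

\begin{lemma}\label{emission}
Assume (a1)--(a3). Then
\begin{equation}\label{duhamel}
\RR\,U(-t)G(t)=\RR\,G(0)+D_{[0,t]}\,,
\end{equation}
and $D_{[0,\infty)}\in L^2(S^2\times\R)$.
\end{lemma}
{\sl Proof:} By (\ref{soliton}) the Fourier transform of the left-hand side is
$$ i\omega e^{i\omega t}\beta_{F(t)}+\hat\varphi(\omega)\sum_a e_a\,e^{i\omega\theta_a(n,t)}\,b_a(n,t)\,. $$
By (\ref{fibre}) its time derivative is
$\hat\varphi(\omega)\sum_a e_ae^{i\omega\theta_a}\partial_tb_a$, which proves (\ref{duhamel}).
Proposition~\ref{apriori} now shows that $D_{[0,t]}$ is bounded in $L^2$. At any given
point it equals $D_{[0,\infty)}$ for large $t$, so Fatou's lemma applies. \quad\QED \vspace{2mm}

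A {\em motion} will mean a collection of curves $q_a\in C^2(\R)$ with
$|\dot q_a|\le\bar v<1$, bounded accelerations and bounded mutual distances. No
equation of motion is imposed. We call it {\em nonradiating} if $D_\R\equiv0$. Let
$s_a(n,\cdot)$ be the inverse function of $\theta_a(n,\cdot)$ and put
$$ A(n,\theta):=\sum_a e_a\,b_a(n,s_a(n,\theta))\,. $$
This function and its derivative in $\theta$ are bounded and continuous. Changing
variables we find $D_\R=\varphi_1*\partial_\theta A$. Thus in a nonradiating motion
{\em the spectrum of $A(n,\cdot)$ lies in $Z$ for every $n$.} The same substitution gives
\begin{equation}\label{chiA}
(\chi*A)(n,\theta)=\sum_a e_a\int_\R\chi(\theta-s+n\cdot q_a(s))\;n\times\dot q_a(s)\,ds
\end{equation}
for any Schwartz function $\chi$.

\begin{proposition}\label{limit}
Assume (a1)--(a3) and let $t_k\to\infty$. Along a subsequence the curves
$s\mapsto q_a(t_k+s)-q_1(t_k)$ converge in $C^2_{\rm loc}(\R)$ to a nonradiating motion
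$\bar q_a$. If $\bar q_a$ and $\bar q_b$ coincide on an open interval and $e_ae_b<0$, then
$\ddot{\bar q}_a=0$ on this interval.
\end{proposition}
{\sl Proof:} Convergence follows from Proposition~\ref{apriori} and the
Arzel\`a--Ascoli theorem. The amplitude of the shifted curves is
$D_{[0,\infty)}(n,\theta+\theta_1(n,t_k))$. It converges locally uniformly to the amplitude
$D_\R$ of the limit. It also tends to zero in $L^2_{\rm loc}$ by Lemma~\ref{emission},
because $\theta_1(n,t_k)\ge(1-\bar v)t_k-|q_1(0)|$. Hence $D_\R\equiv0$.

Where $\bar q_a$ and $\bar q_b$ have equal positions and velocities, the square brackets
in (\ref{lorentz}) for the two particles have the same limit by uniform continuity.
Therefore $(m_a/e_a)\ddot{\bar q}_a=(m_b/e_b)\ddot{\bar q}_b$ there. If the two accelerations are
equal and $e_ae_b<0$, they vanish. \quad\QED

\section{Nonradiating motions in a bounded region}

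So far we have a separate spectral condition for each direction, each in its own
time variable. The first lemma merges them into a condition in the true time.

\begin{lemma}\label{merge}
Assume (a1) and let a nonradiating motion be bounded. Then for any bounded Borel
function $g$ on $\R^3$ the spectrum of $t\mapsto\sum_a e_ag(q_a(t))$ lies in $Z$.
\end{lemma}
{\sl Proof:} Let $|q_a|<d$. Take $\eta\in C_0^\infty(\R)$ and put $\kappa=\varphi_1*\eta'$, a
smooth function supported in some $[-L,L]$. Convolving in {\em time} we obtain a
conserved current $\rho_\kappa=\kappa*\rho$, $j_\kappa=\kappa*j$. Its retarded potentials are
$$ (u,w)(t,x)=\sum_a e_a\int_\R\frac{\kappa(t-s-|x-q_a(s)|)}{4\pi|x-q_a(s)|}\,(1,\dot q_a(s))\,ds\,. $$
The electric field $\EE=-\nabla u-\partial_tw$ is a locally integrable function, because
$|x|^{-2}$ is, and it satisfies
$$ \dv\EE=\rho_\kappa\,,\qquad (\partial_t^2-\Delta)\EE=f:=-\nabla\rho_\kappa-\partial_tj_\kappa\,. $$
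We are going to show that $\EE=0$.

{\em (i) The exterior region.} By conservation of charge and (\ref{chiA}),
$$ \int f(\theta+n\cdot y,y)\,dy=n\times(\kappa*\partial_\theta A)(n,\theta)=0\,. $$
Thus the temporal Fourier transform $\tilde f(\omega,y)$, a distribution supported in
$|y|\le d$, annihilates every function $\psi(\omega)e^{-i\omega n\cdot y}$ with
$\psi\in C_0^\infty(\R)$. For $|x|>|y|$ and $\omega\ne0$ the addition theorem and the
plane-wave expansion \cite[Chap.~2]{CK} give
$$ \frac{e^{i\omega|x-y|}}{4\pi|x-y|}=\frac{\omega}{4\pi}\sum_{l,m}i^{l+1}h^{(1)}_l(\omega|x|)\,
Y_{lm}\Big(\frac{x}{|x|}\Big)\int_{S^2}e^{-i\omega n\cdot y}\,\overline{Y_{lm}(n)}\,dn\,, $$
where $h_l^{(1)}$ are the spherical Hankel functions. The series converges locally
uniformly in $(\omega,y)$ together with all derivatives. Pairing it with $\tilde f$ we see
that for $|x|>d$ the spectrum of $\EE(\cdot,x)$ is contained in $\{0\}$. Being bounded,
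this function is constant. It is also the derivative of a bounded function, namely
of the field built in the same way from $\varphi_1*\eta$. Hence $\EE=0$ for $|x|>d$.

{\em (ii) The interior region.} We use Holmgren's theorem in the following form
\cite[Thm~8.6.8]{Ho}. Let $X_1\subset X_2$ be open convex sets such that every
characteristic hyperplane meeting $X_2$ also meets $X_1$. Then a solution of the
wave equation in $X_2$ which vanishes in $X_1$ is zero.

Put $l=2d+1$, take $T>l$, and let $\Gamma$ be the union of the arcs $q_a([-T-L,T+L])$.
For $|t|<T$ the source $f(t,\cdot)$ is supported in $\Gamma$. Let $x_1\notin\Gamma$,
$|x_1|\le d$. The central projection of $\Gamma$ to a sphere around $x_1$ consists of
rectifiable curves and has zero area. Hence some segment $[x_1,x_0]$ of length $l$
misses $\Gamma$, and necessarily $|x_0|>d$. For small $\varepsilon$ let
$X_1=(-T,T)\times\{|x-x_0|<\varepsilon\}$, and let $X_2$ be the convex hull of $X_1$ and
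$(-T+l,T-l)\times\{|x-x_1|<\varepsilon\}$. Then $f=0$ in $X_2$ and $\EE=0$ in $X_1$. Each function
$t-n\cdot x$, $|n|=1$, has the same range on $X_1$ and on $X_2$, so $\EE=0$ in $X_2$. Since
$\Gamma$ has zero volume and $T$ is arbitrary, $\EE$ vanishes almost everywhere.

Consequently the measures $\rho_\kappa(t)$ vanish. Integrating $g$ against them, we find
that $h=\sum_a e_ag(q_a(\cdot))$ satisfies $\varphi_1*\eta'*h=0$ for every $\eta$. \quad\QED \vspace{2mm}

We shall choose for $g$ the indicator function of a half-space. Then $h$ is a step
function, and step functions with a sparse spectrum are very rigid. The proof
rests on two classical results. The {\em coset ring} of $\R$ is the Boolean algebra
generated by the cosets of all its subgroups. By Cohen's theorem \cite{Co}, a subset
of $\R$ belongs to this ring if its indicator function is the Fourier transform of a
finite measure on the Bohr compactification of $\R$. By Rosenthal's theorem \cite{Ro},
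see also \cite{KL}, a locally finite member of the ring differs by a finite set from a
finite union of two-sided arithmetic progressions.

\begin{lemma}\label{step}
Let $h$ be a piecewise constant function on $\R$ with finitely many values. Suppose
that the number $\nu(T)$ of its jumps in $[-T,T]$ is finite,
$\liminf_{T\to\infty}\nu(T)/T<\infty$, and the spectrum of $h$ lies in $Z$. Then
\begin{equation}\label{combs}
h'(t)=\sum_{p=1}^r\sum_{k\in\Z}\gamma_p(k)\,e^{-ik\omega_pt}
\end{equation}
in the sense of distributions, where $r\ge0$, the numbers $\omega_p>0$ are pairwise
incommensurable, and each $\gamma_p\not\equiv0$ is a finite linear combination of sequences
$z^k$, $|z|=1$. If $\gamma_p(k)\ne0$, then $k\omega_p\in Z$.
\end{lemma}
{\sl Proof:} Every point of $Z$ is isolated, and a bounded function whose spectrum is
one point is an exponential. Therefore $\tilde h=2\pi\sum_{\omega\in Z}c_\omega\delta_\omega$, where
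$$ c_\omega=\lim_{T\to\infty}\frac1{2T}\int_{-T}^Th(t)e^{i\omega t}\,dt\,. $$
Integration by parts and the assumption on $\nu$ show that $|\omega c_\omega|\le C$. Let
$\Lambda(s)$ be the jump of $h$ at $s$, with $\Lambda(s)=0$ at points of continuity. If
$\psi\in C_0^\infty(\R)$ is even and $\psi(0)=1$, then
$$ \Lambda(s)=\lim_{L\to\infty}\int\psi(L(t-s))\,dh(t)
=\lim_{L\to\infty}\sum_{\omega\in Z}(-i\omega c_\omega)\,\frac{\tilde\psi(\omega/L)}{L}\,e^{-i\omega s}\,. $$
By (\ref{Zdef}) the sum of the absolute values of the coefficients is bounded uniformly
in $L\ge1$. By weak compactness, $\Lambda$ is therefore the Fourier transform of a finite
measure on the Bohr compactification. It takes finitely many values, so the indicator
function of each set $\{\Lambda=\lambda\}$, $\lambda\ne0$, is a polynomial in $\Lambda$ and is again such a
transform. These sets are locally finite, and the two quoted theorems apply to them.

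By inclusion and exclusion, $h'$ is thus a finite linear combination of Dirac combs
carried by arithmetic progressions and of single point masses. We collect the combs
with commensurable steps into periodic measures and drop those which vanish. Their
Fourier series are the inner sums in (\ref{combs}). The single point masses contribute an
absolutely continuous part to the Fourier transform of $h'$, which is supported in $Z$,
so they are absent. The last claim holds because the lattices $\omega_p\Z$ meet only at
zero. \quad\QED

\begin{theorem}\label{bounded}
Assume (a1) and (a4). In a bounded nonradiating motion the measure
$\rho(t)=\sum_a e_a\delta_{q_a(t)}$ is independent of $t$.
\end{theorem}
{\sl Proof:} Fix a unit vector, denote by $x_a(t)$ the component of $q_a(t)$ along it, and put
$$ h_c(t):=\sum_{a:\ x_a(t)>c}e_a\,,\qquad c\in\R\,. $$
By Lemma~\ref{merge} the spectrum of $h_c$ lies in $Z$. Almost every $c$ is a regular value
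of all the functions $x_a$. If $\nu_c(T)$ counts the pairs $(a,t)$ with $|t|\le T$ and
$x_a(t)=c$, then $\int\nu_c(T)\,dc=\sum_a\int_{-T}^T|\dot x_a|\,dt\le2NT$. By Fatou's lemma,
$h_c$ satisfies the hypotheses of Lemma~\ref{step} for almost every $c$. Let us call such
levels good.

For a good $c$ we apply to the sequences in (\ref{combs}) the Skolem--Mahler--Lech theorem
\cite{Le}. It says that there is an integer $M\ge1$ such that, on each residue class modulo $M$,
each $\gamma_p$ either vanishes identically or has only finitely many positive zeros.

Assume first {\em (a4)}(i). If $r\ge1$, then $\gamma_1$ does not vanish on some residue class, so
$Z$ contains an infinite arithmetic progression. Hence $r=0$, and $h_c$ is constant almost
everywhere for every good $c$. Multiplying by $e^{i\xi c}$ and integrating over $c$ in an
interval containing the ranges of all the $x_a$, we find that $\sum_a e_ae^{i\xi x_a(t)}$ is
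independent of $t$. Since $\xi$ and the unit vector are arbitrary, the Fourier transform of
$\rho(t)$ is independent of $t$.

Assume now {\em (a4)}(ii). Each $\gamma_p$ vanishes on $M\Z$. Otherwise it would be nonzero at all
positive multiples of some integer $M'$, and the symmetric set $Z$ would contain
$M'\omega_p\Z$. Let $\Sigma_c$ be the family of the $M^r$ numbers
$$ \sigma=\sum_{p=1}^r\frac{2\pi l_p}{M\omega_p}\,,\qquad l_p\in\{0,\dots,M-1\}\,. $$
Summation over the shifts $t\mapsto t+\sigma$ annihilates all terms in (\ref{combs}) with
$k\notin M\Z$. Thus
\begin{equation}\label{tiling}
\sum_{\sigma\in\Sigma_c}h_c(t+\sigma)\quad\mbox{is constant almost everywhere.}
\end{equation}
Each $\omega_p$ is a rational multiple of a point of $Z$, so there are only countably many
possibilities for $\Sigma_c$.

Suppose that one of the $x_a$ is not constant. Its range contains uncountably many good
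levels. Hence we can find levels $c_0<c_1<\dots<c_K$ in this range which have a common
family $\Sigma$, with $K>N\,\#\Sigma$. By (\ref{tiling}), for each $i=1,\dots,K$ the sum of $e_b$
over the pairs $(b,\sigma)$ with $c_{i-1}<x_b(t+\sigma)\le c_i$ is constant almost everywhere.
The constant is not zero, because the charges have one sign and $x_a$ spends a positive
time in $(c_{i-1},c_i)$. At almost every time, each of $K$ disjoint intervals then contains one
of the $N\,\#\Sigma$ points $x_b(t+\sigma)$, which is impossible. Hence all the $x_a$ are
constant. \quad\QED

\section{Nonradiating motions with an unbounded orbit}

A travelling system cannot keep its frequencies in a discrete set for all directions at
once, because of the Doppler shift. The next lemma makes this precise.

\begin{lemma}\label{doppler}
Assume (a1). In an unbounded nonradiating motion $A(n,\theta)$ is independent of $\theta$.
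\end{lemma}
{\sl Proof:} Let $0\ne\omega\in Z$. Choose $\chi$ with $\tilde\chi\in C_0^\infty(\R)$ equal to one near
$\omega$ and to zero near the other points of $Z$. The function $(\chi*A)(n,\cdot)$ is bounded and
its spectrum lies in $\{\omega\}$, so
$$ (\chi*A)(n,\theta)=c(n)\,e^{-i\omega\theta}\,. $$
Write $s_1=s_1(n,\theta)$. Since the mutual distances are bounded,
$$ |q_a(s)-q_1(s_1)|\le C+|s-s_1|\,,\qquad
|\theta-s+n\cdot q_a(s)|\ge(1-\bar v)|s-s_1|-C\,. $$
Hence (\ref{chiA}) can be differentiated in $n$ along a unit vector $\tau\perp n$, and in the
factor $\tau\cdot q_a(s)$ which appears we may replace $q_a(s)$ by $q_1(s_1)$ with a bounded
error. This gives
$$ \partial_\tau c(n)\,e^{-i\omega\theta}=-i\omega\,\big(\tau\cdot q_1(s_1)\big)\,c(n)\,e^{-i\omega\theta}+O(1) $$
uniformly in $\theta$. If $c(n)\ne0$, then $\tau\cdot q_1$ is bounded for all $\tau\perp n$. As $c$ is
continuous, this would happen for two nonparallel directions $n$, and the motion would be
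bounded. Thus $c\equiv0$. The spectrum of the bounded function $A(n,\cdot)$ is therefore
contained in $\{0\}$. \quad\QED \vspace{2mm}

Given $n$, we complete it to a right-handed orthonormal basis $n',n'',n$ and put
$\ell=n'+in''$, so that $\ell\cdot\ell=\ell\cdot n=0$ and $\ell\times n=i\ell$. The complex numbers
$$ \zeta_a(\theta):=\ell\cdot q_a(s_a(n,\theta)) $$
are the apparent positions of the particles for a distant observer in the direction $n$. They
are Lipschitz functions of $\theta$ with bounded differences.

\begin{lemma}\label{powers}
If $A$ is independent of $\theta$ for all directions, then for every $n$ the sums
$p_k(\theta):=\sum_a e_a\zeta_a(\theta)^k$, $k\ge0$, are polynomials in $\theta$.
\end{lemma}
{\sl Proof:} Let $\chi\in C_0^\infty(\R)$ have zero integral and fix $\theta$. The function
$$ I(\xi):=\sum_a e_a\int_\R\chi(\theta-s+\xi\cdot q_a(s))\;\dot q_a(s)\cdot(\ell\times\xi)\,ds $$
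is smooth for real $\xi$ near $S^2$, and by (\ref{chiA}) it vanishes on $S^2$. Hence
$I=(\xi^2-1)I_1$ with a smooth $I_1$. The operator $\partial=\ell\cdot\nabla_\xi$ satisfies
$\partial(\xi^2-1)=2\ell\cdot\xi$ and $\partial(\ell\cdot\xi)=0$, and both $\xi^2-1$ and $\ell\cdot\xi$ vanish at
$\xi=n$. Therefore $\partial^kI(n)=0$ for all $k$. Since $\partial(\ell\times\xi)=0$, this reads
$$ 0=i\sum_a e_a\int_\R\chi^{(k)}(\theta-\theta_a(n,s))\,(\ell\cdot q_a)^k\,(\ell\cdot\dot q_a)\,ds
=\frac{i}{k+1}\,\big(\chi^{(k)}*p_{k+1}'\big)(\theta)\,. $$
Thus $p_{k+1}^{(k+2)}=0$ in the sense of distributions. \quad\QED \vspace{2mm}

A set $\mathcal C$ of indices will be called a {\em cluster} on an open interval if throughout the
interval its members have a common position, which is different from the positions of all
the other particles. The cluster is {\em charged} if $\sum_{a\in\mathcal C}e_a\ne0$.

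\begin{theorem}\label{kinematic}
Assume (a1) and (a4). In any nonradiating motion a charged cluster has zero acceleration.
\end{theorem}
{\sl Proof:} If the motion is bounded, then by Theorem~\ref{bounded} the cluster stays in a
fixed finite set, so it is at rest. Let the motion be unbounded, and let $q$ be the position of
the cluster. Fix a time $s_0$ in its interval and put $v=\dot q(s_0)$, $w=\ddot q(s_0)$.

Each world line not belonging to the cluster meets the light cone with vertex $(s_0,q(s_0))$ in
two points. We can therefore choose $n$ outside the linear span of $v$ and $w$ in such a way that
the light ray $s\mapsto(s,q(s_0)+(s-s_0)n)$ meets none of these world lines. Then for $\theta$ near
$\theta_0=s_0-n\cdot q(s_0)$ the apparent position $\zeta(\theta)$ of the cluster differs from those of
the other particles. Thus it is an atom of the measure $\sum_a e_a\delta_{\zeta_a(\theta)}$ on $\C$.

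A finitely supported measure on $\C$ is determined by the integrals of the powers $z^k$. Hence
there is a least $r\ge0$ with $p_r\not\equiv0$, and by the binomial formula
$$ \sum_a e_a(\zeta_a-\zeta_1)^r=p_r\,,\qquad
\sum_a e_a(\zeta_a-\zeta_1)^{r+1}=p_{r+1}-(r+1)\,\zeta_1\,p_r\,. $$
The left-hand sides are bounded, and the $p_k$ are polynomials by Lemmas~\ref{doppler} and
\ref{powers}. So $p_r$ is a nonzero constant, and $\zeta_1$ differs from a polynomial by a bounded
function. As $\zeta_1$ is Lipschitz, $\zeta_1(\theta)=\alpha\theta+O(1)$ for some $\alpha\in\C$. All the sums
$\sum_a e_a(\zeta_a-\alpha\theta)^k$ are then bounded polynomials, that is, constants. Thus the measure
$\sum_a e_a\delta_{\zeta_a(\theta)-\alpha\theta}$ does not depend on $\theta$, and $\zeta(\theta)-\alpha\theta$ is
constant near $\theta_0$.

We have shown that $d\zeta/d\theta=\ell\cdot\dot q/(1-n\cdot\dot q)$ is constant near $s_0$.
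Differentiating, we see that the real vector
$$ y=(1-n\cdot v)\,w+(n\cdot w)\,v $$
satisfies $\ell\cdot y=0$, so it is a multiple of $n$. By the choice of $n$ it vanishes. Then
$n\cdot w=n\cdot y=0$, and consequently $w=0$. \quad\QED

\begin{remark}\label{hyperbola}{\rm
The bound on the mutual distances cannot be dropped here. Let two equal charges move along the
first axis with the coordinates $\pm(1+v^2s^2)^{1/2}$, $0<v<1$. Their coordinates at the retarded
time $\theta$ are the two roots of $x^2=1+v^2(\theta+n_1x)^2$. The sum of the roots is linear in $\theta$,
so $A$ is independent of $\theta$. This accelerated pair emits nothing, whatever $\varphi$ is.}
\end{remark}

\section{Long time behavior}

We return to solutions of (\ref{maxwell}), (\ref{lorentz}). With $V=\varphi*\varphi*(4\pi|x|)^{-1}$, the
electrostatic energy of a configuration is, up to a constant,
$$ W(q_1,\dots,q_N):=\sum_a e_a\Phi(q_a)+\sum_{a<b}e_ae_bV(q_a-q_b)\,. $$

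\begin{theorem}\label{main}
Assume (a1)--(a4). Then the following holds as $t\to\infty$.\\
(a) $\ddot q_a(t)\to0$ and $\dot q_a(t)-\dot q_b(t)\to0$ for all $a,b$.\\
(b) There is a divergence-free field $G_+\in L^2$ such that
$$ \Big\|F(t)-\sum_a e_aS_{\dot q_a(t)}(\cdot-q_a(t))-U(t)G_+\Big\|_{L^2(\R^3)}\to0\,. $$
(c) If the curves $q_a$ are bounded, then $\dot q_a(t)\to0$ and $(q_1(t),\dots,q_N(t))$ approaches the
set of critical points of $W$.\\
(d) If $N=1$ and there are no external fields, then $\dot q_1(t)$ converges to a velocity $v_+$,
$|v_+|<1$, and (b) holds with $S_{v_+}$ in place of $S_{\dot q_1(t)}$.
\end{theorem}
{\sl Proof:} (a) Let $\bar q_a$ be any limit motion from Proposition~\ref{limit}. The boundaries of the
closed sets $\{s:\bar q_a(s)=\bar q_b(s)\}$ are nowhere dense. Near any time outside them the particles
split into clusters. A charged cluster has zero acceleration by Theorem~\ref{kinematic}. A neutral one
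contains charges of both signs, and it has zero acceleration by Proposition~\ref{limit}. By continuity
$\ddot{\bar q}_a\equiv0$. Since the mutual distances are bounded, all the velocities are equal. As the sequence
$t_k$ was arbitrary, (a) follows.

(b) By {\em (a3)} there is a constant $C$ such that $D_{[0,t]}$ equals $D_{[0,\infty)}$ for
$\theta<\theta_1(n,t)-C$ and vanishes for $\theta>\theta_1(n,t)+C$. Between these values it tends to zero
uniformly by (a). Since $D_{[0,\infty)}\in L^2$ and $\theta_1(n,t)\to\infty$ uniformly in $n$, we get
$D_{[0,t]}\to D_{[0,\infty)}$ in $L^2$. By (\ref{duhamel}), $U(-t)G(t)$ converges to some $G_+$.

(c) Free waves whose Fourier transforms are smooth and compactly supported away from $k=0$ tend to zero
uniformly in space. By density,
\begin{equation}\label{disperse}
\|\psi*U(t)G_+\|_\infty\to0\quad\mbox{for every }\psi\in L^2(\R^3)\,.
\end{equation}
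If the curves are bounded, so is every limit motion. Its constant velocities then vanish, whence
$\dot q_a\to0$. By (b) and (\ref{disperse}), $\varphi*E$ differs from $-\sum_b e_b\nabla V(\cdot-q_b)$ by a
uniformly small term, and $\nabla V(0)=0$. Now (\ref{lorentz}) and (a) give $\nabla W(q(t))\to0$, and the claim
follows by compactness.

(d) We drop the index and put $\Pi(F)=\int E\times B\,dx$. Applying (\ref{maxwell}) to mollified fields and
passing to the limit, we get
$$ \frac{d}{dt}\Pi(F)=-\int\big[(\varphi*\rho)E+(\varphi*j)\times B\big]\,dx\,. $$
Hence $m\dot q(1-\dot q^2)^{-1/2}+\Pi(F)$ is conserved, and so is $\Pi(U(t)G_+)$. We insert (b) into $\Pi(F)$.
The mixed terms tend to zero by (\ref{disperse}), because the fields $S_v$ with $|v|\le\bar v$ form a compact
set in $L^2$. Thus $P(\dot q(t))$ converges, where
$$ P(v):=\frac{mv}{\sqrt{1-v^2}}+e^2\,\Pi(S_v)\,. $$
By symmetry $\Pi(S_v)$ is parallel to $v$, and
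$$ v\cdot\Pi(S_v)=\|v\times E_v\|^2=\int\frac{|v\times k|^2\,\hat\varphi(k)^2}{(k^2-(v\cdot k)^2)^2}\,\frac{dk}{(2\pi)^3}\,. $$
So $P(v)$ has the direction of $v$ and its length increases strictly with $|v|$. The map $P$ is therefore
continuous and injective on the ball $|v|\le\bar v$, and $\dot q(t)$ converges. \quad\QED \vspace{2mm}

It remains to show that for one charge {\em (a4)} cannot be weakened. The motions we need are those of
Schott \cite{Sch}. Part (b) below is an exact version of the oscillations proposed in \cite{BW}.

\begin{theorem}\label{converse}
Let $N=1$, assume (a1), and suppose that $\omega_0\Z\subset Z$ for some $\omega_0>0$.\\
(a) For any $m$ and $e$ there is a smooth confining potential $\Phi$ for which the equations with
$B_{\rm ex}=0$ have a solution in which the charge moves uniformly on a circle.\\
(b) If $\varphi$ is smooth, then for any $e$ there is a mass $m>0$ for which such a solution exists without
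external fields.
\end{theorem}
{\sl Proof:} Let $q(t)=r\,u(t)$, where $u(t)=(\cos\Omega t,\sin\Omega t,0)$, $\Omega$ is a positive multiple of
$\omega_0$, and $0<r\Omega<1$. Then $A(n,\cdot)$ has the period $2\pi/\Omega$, so $D_\R=\varphi_1*\partial_\theta A=0$.
Consequently the bounded function $D_{(-\infty,t]}$ vanishes for $|\theta-t|>R+r$ and belongs to $L^2$. We put
$$ G(t)=U(t)\,\RR^{-1}D_{(-\infty,t]}\,,\qquad F(t)=eS_{\dot q(t)}(\cdot-q(t))+G(t)\,. $$
The identity (\ref{duhamel}) holds for this $G$. Its derivation used only the Maxwell equations, and it
determines the field from its initial value. Hence $F$ is a finite-energy solution of (\ref{maxwell}).

By construction $F(t)$ is obtained from $F(0)$ by the rotation through $\Omega t$, and it is invariant under
reflection in the plane of the orbit. The force which it exerts on the charge thus lies in this plane. It
does no work, because $\|F(t)\|$ is constant. Hence it equals $\lambda q(t)$ with a real constant $\lambda$. For a
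radial potential the equation (\ref{lorentz}) reduces to
\begin{equation}\label{balance}
-\frac{m\Omega^2}{\sqrt{1-r^2\Omega^2}}=\lambda-\frac{e\,\Phi'(r)}{r}\,.
\end{equation}
This prescribes only the number $\Phi'(r)$, and (a) follows.

To prove (b) it suffices to choose $\Omega$ and $r$ with $\lambda<0$. The comoving field exerts no force, since
$\hat E_v$ is odd. As $r\to0$, the function $r^{-1}D_{(-\infty,0]}$ converges uniformly, with supports in a fixed
compact set, to $e\int_{-\infty}^0\varphi_1(\theta-s)\,n\times\ddot u(s)\,ds$. In view of $\hat\varphi(\pm\Omega)=0$, the
Fourier transform of this limit is
$$ e\Omega^2\,\hat\varphi(\omega)\;n\times\frac{i\omega u(0)-\dot u(0)}{\omega^2-\Omega^2}\,. $$
Thus $r^{-1}G(0)$ converges in $L^2$. By (\ref{invert}) the electric part of its limit has the Fourier transform
$e\Omega^2\hat\varphi(k)\,u_\perp/(k^2-\Omega^2)$, where $u_\perp$ is the component of $u(0)$ orthogonal to $k$. The
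magnetic force is $O(r^2)$. Therefore
$$ \lim_{r\to0}\lambda=\frac{e^2\Omega^2}{3\pi^2}\int_0^\infty\frac{\omega^2\hat\varphi(\omega)^2}{\omega^2-\Omega^2}\,d\omega\,. $$
Let $\Omega\to\infty$ through the multiples of $\omega_0$. Since $\hat\varphi$ is a Schwartz function vanishing at $\Omega$,
the region $\omega>\Omega/2$ is negligible, and the right-hand side tends to
$-\frac{e^2}{3\pi^2}\int_0^\infty\omega^2\hat\varphi^2\,d\omega<0$. So $\lambda<0$ for a large $\Omega$ and a small $r$, and
(\ref{balance}) with $\Phi=0$ defines a positive mass. \quad\QED

\begin{remarks}{\rm
(a) The two theorems settle the problem for one charge. All solutions come to rest in all confining
potentials if and only if $Z$ contains no set $\omega_0\Z$. For a smooth $\varphi$ the same condition is necessary
and sufficient for all solutions without external fields to become asymptotically uniform, for all masses.\\
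(b) For charges of both signs we do not claim that {\em (a4)}(i) is necessary. Nor do we treat solutions in
which some of the mutual distances are unbounded. By Remark~\ref{hyperbola}, absence of radiation does not
by itself exclude acceleration in that case, and the equations of motion would have to be used more
fully.}
\end{remarks}

\end{document}
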